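\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\AC}{\mathrm{AC}^0}

\title{A Switching Lemma for the Random Greedy Algorithm\\
Applied to Parallel Search in $\AC$ Independence Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a randomized parallel algorithm that finds a maximal independent
set in any independence system whose membership test is a bounded-depth
circuit. For a circuit of size $N$ and depth $d$, possibly with negations,
it uses $(\log N)^{O(d)}$ time and $N^{O(1)}$ processors. Thus, whenever
the decision problem is in $\AC$, the search problem is in RNC. The output
is exactly the set chosen by the greedy algorithm in a random order. The
main tool is a switching lemma for the restrictions that the greedy
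algorithm itself generates, whose coordinates are far from independent.
\end{abstract}

\section{Introduction}

A maximal member of a hereditary family of sets is easy to find
sequentially: consider the elements one at a time and keep each one that
fits. Karp, Upfal, and Wigderson \cite{KUW} asked when a fast parallel
membership test yields a fast parallel search. They showed that a test used
as a black box does not, even if it merely checks cardinality bounds. For
explicitly given tests, most work has concerned the simplest kind, a list
of forbidden sets. In this paper we answer the question for every test in
$\AC$.

Given a circuit of size $N$ and depth $d$ that recognizes the dependent
sets, our algorithm returns a maximal independent set. It uses
$(\log N)^{O(d)}$ time and $N^{O(1)}$ processors on an EREW-PRAM. It
reports failure with probability at most $1/N$ and never returns a wrong
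answer. The time is polylogarithmic for constant $d$, and is $N^{o(1)}$ for
$d=o(\log N/\log\log N)$. The circuit need not be monotone, and the minimal
dependent sets may be large and exponentially numerous.

The result covers every hereditary property expressible in first-order
logic (see \S\ref{relSec}). With quasi-polynomially many queries, the
circuit can be replaced by an oracle. In that setting the exponent $O(d)$
is best possible up to a constant factor (see \S\ref{oracleSec}).

\subsection{Related Work}

Maximal independent sets in graphs can be found in NC \cite{KW,Luby,ABI}.
For an arbitrary independence system on $n$ elements, Karp, Upfal, and
Wigderson \cite{KUW} give a randomized algorithm that takes $O(\sqrt n)$
rounds of queries. Khanna, Putterman, and Song \cite{KPS} improve this for
matroids. We know of no published bound better than $O(\sqrt n)$ rounds for
general circuits of depth three.

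Monotone circuits of depth two give the maximal-independent-set problem for
hypergraphs, whose parallel complexity is raised in \cite{KR,BL}. Kelsen
\cite{Kelsen}, analyzing an algorithm of Beame and Luby \cite{BL}, placed
it in RNC when the edges have bounded size $r$. Harris \cite{Harris}
improved the time to roughly $(\log n)^{2^r}$ and derandomized the
algorithm. Bercea, Goyal, Harris, and Srinivasan \cite{BGHS} obtain time
$n^{o(1)}$ for polynomially many edges of any size. Our theorem includes
this problem, but most of the construction is devoted to the circuits that
cannot be written as a short list of edges.

Computing the greedy set for a prescribed order is P-complete, already for
graphs \cite{Cook}. For a random order, Blelloch, Fineman, and Shun
\cite{BFS} showed that polylogarithmically many rounds suffice in graphs,
and Fischer and Noever \cite{FN} gave the tight bound. From \cite{BFS} we
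take the plan of cutting the order into short pieces and bounding the
dependencies inside each piece.

H{\aa}stad's switching lemma \cite{Hastad} shows that a bounded-depth
circuit simplifies when its variables are fixed independently at random.
Our Lemma~\ref{coreCount} adapts Razborov's encoding proof of it
\cite{Razborov}. Our Lemma~\ref{chainCount} uses the fact that a minimal
completion of a set lies inside every term that it completes. This is the
device behind the minimum fragments of Park and Pham \cite{PP}, whose work
builds on \cite{ALWZ}. Counting by altering the greedy order also appears
in the analysis of Yoshida, Yamamoto, and Ito \cite{YYI}. The proof of the
main theorem assumes none of these results.

\subsection{Problem Definitions}

Let $V$ be a set of $n$ elements. We identify subsets of $V$ with their
characteristic vectors.

\paragraph{Independence Systems.}
An {\em independence system} is a family of subsets of $V$, called
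{\em independent}, that contains $\emptyset$ and is closed under taking
subsets. The other subsets are {\em dependent}.

\paragraph{The Search Problem.}
We are given a circuit $C$ of NOT gates and unbounded fan-in AND and OR
gates, with the promise that the sets $S$ with $C(S)=0$ form an
independence system. Its {\em depth} $d\ge1$ counts only AND and OR gates.
Its {\em size} $N\ge\max(n,2)$ bounds the number of gates and wires. The
problem is to find an independent set that is maximal under inclusion.

\paragraph{DNFs.}
A {\em term} is a pair $T=(T^+,T^-)$ of disjoint sets, whose elements are
its {\em variables}. A set $X$ {\em satisfies} $T$ if $T^+\subseteq X$ and
$T^-\cap X=\emptyset$. A {\em DNF} is an ordered list of terms; its value
at $X$ is $1$ if $X$ satisfies one of them and $0$ otherwise. Its
{\em width} is the largest number of variables in a term. It is
{\em monotone} if every $T^-$ is empty, and then we write $T$ for $T^+$.

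\subsection{Related Problems}
\label{relSec}

\paragraph{Minimal Sets.}
Complementing the inputs turns a non-empty family closed under supersets
into an independence system. Hence the algorithm also finds a minterm of
any non-constant monotone function, given a bounded-depth circuit for it.
Allowing negations matters here: some monotone functions in $\AC$ have no
monotone circuits of polynomial size and constant depth \cite{AG}.

\paragraph{First-Order Properties.}
Fix a first-order sentence with a relation symbol $S$, and suppose that on
the given finite structure the relations $S$ satisfying it form an
independence system. Replacing the quantifiers by gates gives a circuit of
constant depth and polynomial size. Thus a maximal $S$ can be found in RNC.

\paragraph{Minimal Spanners.}
For a concrete example, fix $\ell$. Call a set of edges of a graph
independent if, after its deletion, the ends of each original edge are
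still within distance $\ell$. This is a test of depth three. Its minimal
dependent sets are length-bounded cuts, of which there can be exponentially
many. The complement of a maximal independent set is an inclusion-minimal
$\ell$-spanner.

\section{Reduction of Circuits to Lists of Conflicts}
\label{reduceSec}

Give the elements distinct {\em times} in $[0,1]$. The greedy algorithm
considers the elements in order of time. It {\em accepts} an element if the
accepted set remains independent, and {\em rejects} it otherwise. Let $I_t$
be the set accepted by time $t$. Then $I_1$ is a maximal independent set.

\begin{lemma}[Moving Elements]
\label{moveLemma}
\
\begin{enumerate}
\item[(i)] Lowering the times of elements of $I_t$ does not change $I_t$.
\item[(ii)] Suppose $A$ is disjoint from $I_t$ and $I_t\cup A$ is
independent. Then all elements of $A$ have times greater than $t$. Giving
them any new times in $[0,t]$ changes $I_t$ into $I_t\cup A$.
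\end{enumerate}
\end{lemma}
\begin{proof}
Let $I$ be a set of elements with times at most $t$. By induction along the
order, $I=I_t$ if and only if $I$ is independent and each other element
with time at most $t$ forms a dependent set with the earlier elements of
$I$. This criterion holds for $I_t$ after the change in (i), and for
$I_t\cup A$ after the change in (ii). It also shows that no element of $A$
was rejected by time $t$.
\end{proof}

A {\em window} is an interval $J=(a,b]\subseteq[0,1]$. Write $I_J$ for
$I_a$, and $V_J$ for the set of elements with times in $J$. A set
$S\subseteq V_J$ is {\em free in $J$} if $I_J\cup S$ is independent. A
{\em conflict} of $J$ is a minimal subset of $V_J$ that is not free. A DNF
$\Phi$ over $V_J$ {\em represents} a Boolean function $g$ on $J$ if
\[
\Phi(S)=g(I_J\cup S)\qquad\mbox{for every $S$ that is free in $J$.}
\]
Nothing is required of the other sets. For $u\in V$, let $C_u$ be the
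circuit $C$ with input $u$ fixed to $1$.

\begin{lemma}[Conflicts]
\label{conflictLemma}
Suppose $\Phi_u$ represents $C_u$ on $J$. Then every conflict of $J$ that
contains $u$ equals $T^+\cup\{u\}$ for some term $T$ of $\Phi_u$.
\end{lemma}
\begin{proof}
Let $e$ be such a conflict. The set $e-u$ is free and $e$ is not, so $e-u$
satisfies a term $T$ of $\Phi_u$. Its subset $T^+$ is free and also
satisfies $T$. Hence $T^+\cup\{u\}$ is not free, and by minimality it is
$e$.
\end{proof}

We will represent the gates of $C_u$ from the bottom up, on smaller and
smaller windows. Fix $\delta\le1/2$. The {\em middle} $J'$ of $J$ is the
window with the same center and $\delta$ times the length. Let
$D=I_{J'}\setminus I_J$. A set $S\subseteq V_{J'}$ is free in $J'$ exactly
when $D\cup S$ is free in $J$. So a representation on $J$ {\em restricts}
to one on $J'$: set the variables in $D$ to $1$ and the other variables
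outside $V_{J'}$ to $0$.

The only difficult operation is to negate a DNF. We do this in two steps.
The first reduces the task to negating monotone DNFs.

\paragraph{Cores.}
Let $\Phi$ be a DNF over $V_J$. The {\em scan} of a set
$S\subseteq V_{J'}$ starts with $P_0=\emptyset$. In step $i$ it finds the
first term $T_i$ of $\Phi$ such that
\begin{equation}
\label{eligible}
T_i^+\subseteq D\cup S
\qquad\mbox{and}\qquad
T_i^-\cap(D\cup P_{i-1})=\emptyset .
\end{equation}
Let $B_i$ be the set of variables of $T_i$ that lie in
$S\setminus P_{i-1}$. The scan stops if there is no such term or if $B_i$
is empty. Otherwise it continues with $P_i=P_{i-1}\cup B_i$.

A {\em core} of $\Phi$ is a set $P$, free in $J'$, whose scan reaches all
of $P$. In particular $\emptyset$ is a core. For a core $P$, let $M_P$ be
the monotone DNF over $V_{J'}$ with terms
\[
\{\,T^+\setminus D \;:\; T\in\Phi,\ \ T^+\subseteq D\cup V_{J'},\ \
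T^-\cap(D\cup P)=\emptyset\,\}.
\]

\begin{lemma}[Removing Negations]
\label{coreLemma}
Every non-empty core is the union of a smaller core and some variables of a
single term. If $S$ is free in $J'$, then $\Phi(D\cup S)=0$ if and only if
$M_P(S)=0$ for some core $P\subseteq S$.
\end{lemma}
\begin{proof}
Each set $P_i$ in the scan of a free set $S$ is a core. Indeed, replacing
$S$ by $P_i$ makes (\ref{eligible}) more restrictive, but for $r\le i$ all
variables of $T_r$ in $S$ lie in $P_r\subseteq P_i$. So the scan of $P_i$
makes the same first $i$ steps. Taking $S$ to be a core gives the first
claim.

Suppose $\Phi(D\cup S)=0$. Then a term satisfying (\ref{eligible}) has a
negated variable in $S\setminus P_{i-1}$, so $B_i$ is non-empty. The scan
of $S$ therefore stops, at some core $P$, because no term satisfies
(\ref{eligible}). This says that $M_P(S)=0$. Conversely, if $D\cup S$
satisfies a term $T$, then $T^+\setminus D\subseteq S$ is a term of $M_P$
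for every core $P\subseteq S$.
\end{proof}

\paragraph{Trees.}
The second step turns a monotone DNF $M$ over $V_J$ into a decision tree
over $V_{J'}$. A node is a pair $(Q,Z)$ of the elements found so far to be
present and absent, respectively. The root is $(\emptyset,\emptyset)$. A
{\em candidate} at $(Q,Z)$ is a set $A=T\setminus(D\cup Q)$, with $T$ a
term of $M$, such that $A\subseteq V_{J'}\setminus Z$ and $A$ is free in
$J'$.

If there is no candidate, the node is a leaf labeled $0$. If $\emptyset$ is
a candidate, it is a leaf labeled $1$. Otherwise choose a smallest
candidate $A$ and query all of it: the children are
$(Q\cup B,\,Z\cup(A\setminus B))$ for $B\subseteq A$. The {\em depth} of
the tree is the largest value of $|Q|+|Z|$.

\begin{lemma}
\label{treeLemma}
If $S$ is free in $J'$, then $S$ reaches a leaf labeled $M(D\cup S)$.
\end{lemma}
\begin{proof}
At the leaf $(Q,Z)$ reached by $S$ we have $Q\subseteq S$ and
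$Z\cap S=\emptyset$. If the label is $1$, some term lies in $D\cup Q$.
Conversely, if a term $T$ lies in $D\cup S$, then $T\setminus(D\cup Q)$ is
a subset of $S$ and hence a candidate. So the label is not $0$.
\end{proof}

\paragraph{Switching.}
Suppose $\Phi$ represents $g$ on $J$. Let $J''$ be the middle of $J'$, and
let $D'=I_{J''}\setminus I_{J'}$. Find the cores $P$ of $\Phi$. Build the
tree of each $M_P$, with $(J',J'',D')$ in place of $(J,J',D)$. For each $P$
and each leaf $(Q,Z)$ labeled $0$ in its tree, form the pair
\[
\bigl((P\setminus D')\cup Q,\ Z\bigr),
\]
and keep it if it is a term over $V_{J''}$. Call the resulting DNF
{\sc Negate}$(\Phi,J)$. It represents $\neg g$ on $J''$. To see this, let
$S$ be free in $J''$, and apply Lemma~\ref{coreLemma} to $D'\cup S$ and
Lemma~\ref{treeLemma} to $S$.

\section{The Algorithm}
\label{algSec}

Let $K$ be the least power of two that is at least $c\log_2N$, where $c$ is
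a sufficiently large absolute constant. Put
\[
k=2K+1,\qquad \delta=K^{-6}.
\]
By computing each gate together with its complement, rewrite each $C_u$ as
a circuit of size $O(N)$ that has only NOR gates and has height at most
$h=2d+1$.

For $i=1,\ldots,K$, cut each of the intervals $(2^{-i-1},2^{-i}]$ and
$(1-2^{-i},1-2^{-i-1}]$ into $\delta^{-(2h+1)}$ equal windows, called
{\em tiles}. There are $R=2K\delta^{-(2h+1)}=(\log N)^{O(d)}$ tiles. Each
tile $W$ is the last of a sequence of windows
\[
[0,1]\supseteq J_0\supset J_1\supset\cdots\supset J_{2h+1}=W,
\]
each the middle of its predecessor. If $R>n$, the sequential greedy
algorithm is already fast enough, so assume $R\le n$.

The algorithm treats the tiles from left to right. When it reaches $W$, it
knows all greedy decisions before $W$, and hence every $I_{J_i}$.

\begin{tabbing}
99\ \ \=\quad\ \=\quad\ \=\quad\ \=\kill
{\sc Search}$(C)$ \ --- \ {\it Returns the greedy set for a random order,
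or fails.}\\
1\>give each element an independent uniform time in $[0,1]$\\
2\>{\bf for} each tile $W$, from left to right, {\bf do}\\
3\>\>represent each input of each $C_u$ on $J_0$, by a variable or a
constant\\
4\>\>{\bf for} $i=1,\ldots,h$ {\bf do}\\
5\>\>\>{\bf for} each gate $g$ of height $i$ in each $C_u$ {\bf par-do}\\
6\>\>\>\>$\Phi\leftarrow$ the concatenated DNFs of the inputs of $g$,
restricted to $J_{2i-2}$\\
7\>\>\>\>represent $g$ on $J_{2i}$ by {\sc Negate}$(\Phi,J_{2i-2})$\\
8\>\>list the conflicts of $J_{2h}$, and then those of $W$\\
9\>\>{\bf while} some element of $V_W$ is undecided {\bf do}\\
10\>\>\>{\bf for} each undecided $v\in V_W$ {\bf par-do}\\
11\>\>\>\>reject $v$ if some conflict ending at $v$ has all its other
elements accepted\\
12\>\>\>\>accept $v$ if every conflict ending at $v$ has a rejected
element\\
13\>{\bf return} the set of accepted elements
\end{tabbing}

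A conflict of $W$ {\em ends at} its latest element. Lines 11 and 12 use
only the decisions of earlier rounds of the {\bf while} loop. In line 8,
the conflicts of $J_{2h}$ are the minimal non-free sets among those
supplied by Lemma~\ref{conflictLemma}. The conflicts of $W$ are the minimal
sets of the form $e\setminus I_W$, where $e$ is a conflict of $J_{2h}$
contained in $I_W\cup V_W$.

The algorithm stops and reports failure if
\begin{itemize}
\item some time lies in no tile,
\item some DNF has more than $2^{K/2}$ cores, or a core of size more than
$K$,
\item some tree has depth more than $K$, or
\item some {\bf while} loop needs more than $2K+2$ rounds.
\end{itemize}
Until then, each DNF returned by {\sc Negate} has width at most $2K$ and at
most $2^{3K/2}$ terms, and each conflict in line 8 has at most $k$
elements.

The greedy algorithm rejects $v\in V_W$ exactly when it has accepted all
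other elements of some conflict ending at $v$. By induction, lines 11 and
12 make only the greedy decisions. Each round decides at least the earliest
undecided element. Thus the algorithm returns $I_1$ unless it fails.

\section{Complexity Analysis}

It remains to show that failure is unlikely and to count the resources.

\medskip
\noindent{\bf Main Theorem}\ \ {\it
Given a circuit of size $N$ and depth $d$ that defines an independence
system, the algorithm returns a maximal independent set with probability at
least $1-1/N$, and otherwise reports failure. It uses $(\log N)^{O(d)}$
time and $N^{O(1)}$ processors. The implied constants are absolute.}
\medskip

Lemmas \ref{coreCount}--\ref{roundCount} concern a single window $J$ and
its middle $J'$. Condition on the set $V_J$ and on the times of all
elements outside it. This fixes $I_J$, the free sets of $J$, and the
corresponding data for every window containing $J$. It therefore fixes
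every DNF over $V_J$ that the algorithm builds.

Rescale $J$ to $[0,1]$. The elements of $V_J$ then have independent uniform
times, and the greedy algorithm runs on them with the free sets of $J$ as
its independent sets. Let $G_t\subseteq V_J$ be the set it has accepted by
time $t$. Lemma~\ref{moveLemma} applies to $G_t$. The middle is
$(t_*,t_*+\delta]$, where $t_*=(1-\delta)/2\in[1/4,1/2]$, and $D=G_{t_*}$.

We use two estimates. Let $X$ and $A$ be fixed disjoint sets with
$X\cup A$ free in $J$. Then
\begin{align}
\Pr[D=X,\ A\subseteq V_{J'}] &\le (2\delta)^{|A|}\Pr[D=X],
\label{inWindow}\\
\Pr[D=X] &\le 3^{|A|}\Pr[D=X\cup A]. \label{insertion}
\end{align}
Indeed, if $D=X$, then the elements of $A$ have times greater than $t_*$.
Given the history up to $t_*$, these times are independent and uniform in
$(t_*,1]$. This gives (\ref{inWindow}). Now map them affinely from
$(t_*,1]$ onto $(0,t_*]$. By Lemma~\ref{moveLemma}(ii), this maps the event
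$D=X$ injectively into the event $D=X\cup A$. It multiplies volume by
$(t_*/(1-t_*))^{|A|}\ge3^{-|A|}$, which gives (\ref{insertion}).

\begin{lemma}
\label{coreCount}
Let $\Phi$ be a fixed DNF over $V_J$ of width at most $k$. The expected
number of its cores of size $s$ is at most $(12k\delta)^s\le4^{-s}$.
\end{lemma}
\begin{proof}
Consider the pairs $(X,P)$ of disjoint sets such that $X\cup P$ is free in
$J$, $|P|=s$, and the scan of $P$, run with $D=X$, reaches all of $P$. Let
$T_i$, $B_i$, $P_i$ be the data of that scan, and put
\[
A=\bigcup_i(B_i\cap T_i^+),\qquad Y=X\cup A.
\]

We claim that $T_i$ is the first term satisfied by $Y\cup P_{i-1}$. This
set lies between $X\cup P_{i-1}$ and $X\cup P$, so every term it satisfies
meets the conditions (\ref{eligible}) with $S=P$. It is thus enough to show
that it satisfies $T_i$. It contains $T_i^+$, because
$T_i^+\subseteq X\cup P_{i-1}\cup(B_i\cap T_i^+)$. The set $T_i^-$ misses
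$X\cup P_{i-1}$, and so its elements in $P$ lie in $B_i\setminus T_i^+$.
Since the sets $B_1,B_2,\ldots$ are disjoint, none of these elements is in
$A$. This proves the claim.

List the elements of $B_1,B_2,\ldots$ in turn. For each one, record its
position in the corresponding term and whether it is the last of its set.
There are at most $(2k)^s$ records. By the claim, $Y$ and the record
determine $T_1,B_1,T_2,B_2,\ldots$ successively. They therefore determine
$P$, $A$, and $X=Y\setminus A$. By (\ref{inWindow}) and (\ref{insertion}),
the expected number of cores of size $s$ is
\[
\sum_{(X,P)}\Pr[D=X,\ P\subseteq V_{J'}]
\le(6\delta)^s\sum_{(X,P)}\Pr[D=Y]
\le(6\delta)^s(2k)^s. \qedhere
\]
\end{proof}

That proof moves all of $A$ at once, which is possible because $A$ lies in
one free set. The sets queried along a path of a tree are individually
free, but their union need not be. The next lemma moves such sets one at a
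time, each into its own interval.

Fix a monotone DNF $M$ over $V_J$ of width at most $k$, and a {\em root}
$A_0\subseteq V_J$ with at most one element. A {\em chain} is a sequence
$(A_1,Q_1),\ldots,(A_j,Q_j)$ in which the {\em blocks} $A_1,\ldots,A_j$ are
non-empty subsets of $V_J$, disjoint from each other and from $A_0$, and
$Q_i\subseteq A_0\cup\cdots\cup A_{i-1}$. Its {\em size} is
$|A_1|+\cdots+|A_j|$. The chain is {\em valid for} a set $X$ if, for each
$i\ge1$,
\begin{enumerate}
\item[(a)] $A_i$ is disjoint from $X$, and $X\cup A_i$ is free in $J$;
\item[(b)] $M(X\cup Q_i\cup(A_i-v))=0$ for every $v\in A_i$;
\item[(c)] $M(X\cup Q_i\cup A_i)=1$.
\end{enumerate}
It {\em occurs} if it is valid for $D$ and its blocks lie in $V_{J'}$. List
the elements of $A_0,A_1,\ldots,A_j$ in turn, using a fixed order of $V$
within each set. The {\em shape} of the chain consists of the block sizes
and, for each $i$, the positions in this list of the elements of $Q_i$.

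\begin{lemma}[Chains]
\label{chainCount}
Fix a shape with $j$ blocks and size $s$. The expected number of chains of
this shape that occur is at most $(44k^2j\delta)^s$.
\end{lemma}
\begin{proof}
Let $\gamma=1/(8kj)$ and $t_i=t_*-(j-i)\gamma$ for $0\le i\le j$. Then
$t_i\ge1/8$. Let $a_i$ be the size of the $i$th block. Let $\nu_i$ be the
expected number of chains that have the first $i$ blocks of the shape and
are valid for $G_{t_i}$. Thus $\nu_0=1$. We show that
\begin{equation}
\label{recurrence}
\nu_i\le e\,(k/\gamma)^{a_i}\,\nu_{i-1}.
\end{equation}

First we go back from time $t_i$ to time $t_{i-1}$. Fix a set $X$ and a
chain with $i$ blocks that is valid for $X$. Call its first $i-1$ pairs its
{\em prefix}. For each pair of the prefix choose a term witnessing (c), and
let $F$ be the set of elements of $X$ in these terms. Then $|F|\le kj-1$.
Conditions (a) and (b) survive the deletion of elements from $X$. Hence the
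prefix is valid for every set between $F$ and $X$. By
Lemma~\ref{moveLemma}(i), multiplying the times of $F$ by $t_{i-1}/t_i$
maps the event $G_{t_i}=X$ injectively into the event that $G_{t_i}=X$ and
$F\subseteq G_{t_{i-1}}$. This map multiplies volume by
\[
(t_{i-1}/t_i)^{|F|}\ge\Bigl(1-\frac1{kj}\Bigr)^{kj-1}\ge\frac1e .
\]
Sum over $X$ and over chains. We find that $\nu_i$ is at most $e$ times the
expected number of chains that are valid for $G_{t_i}$ and whose prefix is
valid for $G_{t_{i-1}}$.

Next we count the last blocks. Condition on the history up to $t_{i-1}$,
and fix a prefix valid for $G_{t_{i-1}}$. The shape determines $Q=Q_i$. For
a set $A$ of size $a_i$, disjoint from the root and from the blocks of the
prefix, let ${\cal E}_A$ be the event that $(A,Q)$ satisfies (a)--(c) with
$X=G_{t_i}$. On this event the times of $A$ exceed $t_i$. Map them affinely
from $(t_i,1]$ onto $(t_{i-1},t_i]$. This preserves the history up to
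$t_{i-1}$, multiplies volume by at least $\gamma^{a_i}$, and adds exactly
$A$ to $G_{t_i}$. By (c), the new set $G_{t_i}\cup Q$ contains a term of
$M$. By (b), every such term contains $A$.

So let ${\cal E}'_A$ be the event that $G_{t_i}\cup Q$ contains a term of
$M$ and the first such term contains $A$. We have shown, conditionally on
the history, that $\Pr[{\cal E}_A]\le\gamma^{-a_i}\Pr[{\cal E}'_A]$. At
most $k^{a_i}$ of the events ${\cal E}'_A$ hold at once. Hence
$\sum_A\Pr[{\cal E}_A]\le(k/\gamma)^{a_i}$, which proves
(\ref{recurrence}).

Since $j\le s$, it follows that $\nu_j\le(8ek^2j)^s$. By (a), all elements
in the blocks of a chain valid for $D$ have times greater than $t_*$. Given
the history up to $t_*$, they all lie in $V_{J'}$ with probability at most
$(2\delta)^s$. Finally, $16e<44$.
\end{proof}

\begin{lemma}
\label{depthCount}
Let $M$ be a fixed monotone DNF over $V_J$ of width at most $k$. Its tree
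has depth more than $K$ with probability at most $4^{-K}$.
\end{lemma}
\begin{proof}
Follow a path that queries more than $K$ elements, and stop as soon as it
has done so. Let $(Q_i,Z_i)$ be its $i$th node and $A_i$ the set queried
there. The pairs $(A_i,Q_i)$ form a chain with empty root, at most $K+1$
blocks, and size $s>K$. It satisfies (a) and (c) for $D$ because $A_i$ is a
candidate. It satisfies (b) because otherwise a proper subset of $A_i$
would be a candidate. Thus the chain occurs.

Its shape is determined by the block sizes and the answers to the queries,
so there are at most $4^s$ possible shapes of size $s$. For large $K$ we
have $4\cdot44k^2(K+1)\delta\le1/4$. By Lemma~\ref{chainCount}, the
probability is at most $\sum_{s>K}4^{-s}\le4^{-K}$.
\end{proof}

Lemmas \ref{coreCount} and \ref{depthCount} together form the switching
lemma. Chains also bound the number of rounds in the {\bf while} loop.

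\begin{lemma}
\label{roundCount}
Suppose every conflict of $J$ has at most $k$ elements. The {\bf while}
loop for $W=J'$ needs more than $2K+2$ rounds with probability at most
$n4^{-K}$.
\end{lemma}
\begin{proof}
Let $M$ be the monotone DNF whose terms are the conflicts of $J$. For
$S\subseteq V_W$ we have $M(D\cup S)=0$ exactly when $S$ is free in $W$. In
the rest of the proof, ``free'' and ``conflict'' refer to $W$. Run the loop
to completion, and let $\rho(v)$ be the round that decides $v$. The
accepted elements form a free set. For $\rho(v)\ge2$, the fact that $v$ was
not decided a round earlier has the following consequences.
\begin{enumerate}
\item[(A)] If $v$ is accepted, then there is a conflict ending at $v$ in
which every rejected element $u$ has $\rho(u)\ge\rho(v)-1$.
\item[(R)] Suppose $v$ is rejected, $S$ consists of accepted elements
earlier than $v$, and $S\cup\{v\}$ is not free. Then some $u\in S$ has
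$\rho(u)\ge\rho(v)-1$. (The set $S\cup\{v\}$ contains a conflict, and that
conflict ends at $v$.)
\end{enumerate}

Suppose $\rho(v_0)>2K+2$. We grow a chain with root $\{v_0\}$. Let $U$ be
the union of the root and the blocks so far. We maintain a {\em current}
element $v\in U$, initially $v_0$, such that no rejected element of $U$ is
earlier than $v$. A step has two cases.

{\em The current element $v$ is accepted.} Let $f$ be the conflict given by
(A), and let $Q$ be the set of accepted elements of $U$. By the invariant,
$f\setminus Q$ is disjoint from $U$. Choose a minimal
$A\subseteq f\setminus Q$ such that $Q\cup A$ is not free. The set $A$ is
free, because $A\subseteq f-v$. It contains a rejected element, because the
accepted elements form a free set. Append $(A,Q)$ to the chain, and make
the earliest rejected element of $A$ current.

{\em The current element $v$ is rejected.} Let $Q$ consist of $v$ and the
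accepted elements of $U$ that are earlier than $v$. If $Q$ is not free, put
$A=\emptyset$ and append nothing. Otherwise take a conflict $f$ ending at
$v$ whose other elements are accepted. Again $f\setminus Q$ is disjoint
from $U$. Choose a minimal $A\subseteq f\setminus Q$ such that $Q\cup A$ is
not free. The set $A$ is non-empty and free; append $(A,Q)$. In either
event, make current the element that (R) provides in $(Q-v)\cup A$.

Each step preserves the invariant and lowers the value of $\rho$ at the
current element by at most one. The two cases alternate, and the first
always appends a block. So within $2K+2$ steps the size exceeds $K$; stop
as soon as it does. The resulting chain occurs, has $j\le K+1$ blocks, and
has size $s$ with $K<s\le K+k$.

Its shape is determined by the block sizes, by which of the $s+1$ listed
elements are accepted, by their order in time, and by which of them was
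current when each block was appended. Since $s+1\le4K$, the number of
possible shapes of size $s$ is at most
\[
2^s\cdot2^{s+1}\cdot(s+1)!\cdot(s+1)^s\le(128K^2)^s.
\]
For large $K$ we have $128K^2\cdot44k^2(K+1)\delta\le1/4$. Apply
Lemma~\ref{chainCount}, and sum over $s>K$ and over at most $n$ roots.
\end{proof}

\paragraph{Failure Probability.}
Some time lies in no tile with probability at most $n2^{-K}$. For the other
failures, regard the computation for each tile as defined by the times
alone, using the true greedy sets. It then does not depend on whether the
computations for other tiles succeed.

Consider a call {\sc Negate}$(\Phi,J)$. Whether the gates of smaller height
were represented without failure is fixed by the conditioning for $J$. If
they were, $\Phi$ has width at most $k$. By Lemma~\ref{coreCount} and
Markov's inequality, the cores violate their limits with probability at
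most $4^{-K}+2\cdot2^{-K/2}$. The conditioning for $J'$ fixes the cores and
the DNFs $M_P$. By Lemma~\ref{depthCount} applied to $J'$, one of at most
$2^{K/2}$ trees is too deep with probability at most $2^{K/2}4^{-K}$.

There are $O(nN)$ calls per tile and $R\le n$ tiles. Adding the bound of
Lemma~\ref{roundCount}, applied to $J_{2h}$, for each tile gives a total
failure probability of $O(N^32^{-K/2})$. This is at most $1/(2N)$ for large
$c$.

\paragraph{Time.}
One evaluation of $C$ tests whether a set is free, in $O(d\log N)$ time. By
Lemma~\ref{coreLemma}, the cores can be listed in at most $K+1$ stages. In
a stage, extend every known core by every subset of the variables of every
term, test the results by scanning them, and remove duplicates. A set being
tested has at most $K+k$ elements, so its scan has $O(K)$ steps. Each tree
is built level by level in at most $K+1$ stages. A violation of a limit is
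detected in the stage where it first arises. Line 8 and each round of the
{\bf while} loop need only tests of freeness and comparisons of small sets.
Thus a tile takes $d^{\,2}(\log N)^{O(1)}$ time, and the $R$ tiles take
$(\log N)^{O(d)}$ time.

\paragraph{Processors.}
Each stage examines $N^{O(1)}2^{O(K)}=N^{O(1)}$ sets, with polynomially
many processors for each. The exponent does not grow with $d$, because the
bounds on the output of {\sc Negate} are the same at every height. This
completes the proof of the Main Theorem.

\subsection{The Intuition for Graphs}

Let the dependent sets be those that contain an edge of a graph, and fix a
vertex $u$. Suppose no neighbor of $u$ has been accepted by time $t$. Call
a neighbor {\em available} if it could still be accepted. Moving one
available neighbor to a time before $t$ adds it to $I_t$ and changes
nothing else. The move can be undone, because the moved vertex is now the
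only accepted neighbor of $u$. Consequently
\[
\E\bigl[\mbox{number of available neighbors of $u$};\
\mbox{no neighbor is accepted}\bigr]\le\frac{1-t}{t}.
\]
So a window much shorter than $t$ is unlikely to contain a conflict of size
two at $u$. Lemma~\ref{chainCount} repeats this argument with minimal
completions of terms in place of single neighbors.

The example also shows why the usual proof of the switching lemma does not
carry over. That proof fixes the variables of many terms at once. If the
neighbors of $u$ form a clique, no two of them can be added together. We
therefore split the switch in two. Cores deal with the negated variables,
and involve only elements of one free set. Trees deal with elements that
exclude each other, and involve only monotone conditions, which can be
carried back in time.

\subsection{Using Only an Oracle}
\label{oracleSec}

Suppose the system has a circuit of known size $N$ and depth $d$, but we
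can only ask whether given sets are independent. Draw the times as before.
For each tile $W$, ask in one round about $I_W\cup S$ for all
$S\subseteq V_W$ with $|S|\le k$. Whenever {\sc Search} would succeed with
these times, every conflict of $W$ has at most $k$ elements, so the answers
determine the greedy decisions in $W$. Hence $(\log N)^{O(d)}$ rounds of
$N^{O(\log N)}$ queries suffice, with probability at least $1-1/N$.

The exponent must grow linearly with $d$. Karp, Upfal, and Wigderson
\cite{KUW} show that a randomized algorithm making $p$ independence queries
per round needs $\Omega((m/\log(mp))^{1/3})$ expected rounds to find a
maximal independent set in partition matroids on $m$ elements. Such a
matroid has a membership formula of fan-in two and depth $O(\log m)$. Cut
this formula into $\lfloor d/2\rfloor$ layers and write each piece as a
DNF. For fixed $d$ and large $m$, this gives a circuit of depth $d$ and
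size $N=\exp(m^{O(1/d)})$. With $p=N^{O(\log N)}$ and $d$ larger than an
absolute constant, the lower bound is $(\log N)^{\Omega(d)}$.

\subsection{Using Finitely Many Random Bits}

The algorithm uses the times only to compare them with each other and with
the endpoints of windows. Because $K$ is a power of two and $R\le n$, these
endpoints are multiples of $2^{-b}$ for some $b=O(\log N)$ with $b\ge K$.
Draw only the first $b$ bits of each time, and report failure if two
elements receive the same bits. This adds at most $n^22^{-K}\le1/(2N)$ to
the failure probability.

\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AG} M.~Ajtai and Y.~Gurevich. Monotone versus positive.
{\em J.~ACM} 34, 1987.

\bibitem{ABI} N.~Alon, L.~Babai, and A.~Itai. A fast and simple randomized
parallel algorithm for the maximal independent set problem.
{\em J.~Algorithms} 7, 1986.

\bibitem{ALWZ} R.~Alweiss, S.~Lovett, K.~Wu, and J.~Zhang. Improved bounds
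for the sunflower lemma. {\em Ann.\ of Math.} 194, 2021.

\bibitem{BL} P.~Beame and M.~Luby. Parallel search for maximal independence
given minimal dependence. In {\em Proc.\ SODA}, 1990.

\bibitem{BGHS} I.~O. Bercea, N.~Goyal, D.~G. Harris, and A.~Srinivasan. On
computing maximal independent sets of hypergraphs in parallel. In
{\em Proc.\ SPAA}, 2014.

\bibitem{BFS} G.~E. Blelloch, J.~T. Fineman, and J.~Shun. Greedy sequential
maximal independent set and matching are parallel on average. In
{\em Proc.\ SPAA}, 2012.

\bibitem{Cook} S.~A. Cook. A taxonomy of problems with fast parallel
algorithms. {\em Information and Control} 64, 1985.

\bibitem{FN} M.~Fischer and A.~Noever. Tight analysis of parallel
randomized greedy MIS. In {\em Proc.\ SODA}, 2018.

\bibitem{Harris} D.~G. Harris. Derandomized concentration bounds for
polynomials, and hypergraph maximal independent set.
{\em ACM Trans.\ Algorithms} 15, 2019.

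\bibitem{Hastad} J.~H{\aa}stad. Almost optimal lower bounds for small depth
circuits. In {\em Proc.\ STOC}, 1986.

\bibitem{KR} R.~M. Karp and V.~Ramachandran. Parallel algorithms for
shared-memory machines. In {\em Handbook of Theoretical Computer Science},
vol.~A, 1990.

\bibitem{KUW} R.~M. Karp, E.~Upfal, and A.~Wigderson. The complexity of
parallel search. {\em J.~Comput.\ System Sci.} 36, 1988.

\bibitem{KW} R.~M. Karp and A.~Wigderson. A fast parallel algorithm for the
maximal independent set problem. {\em J.~ACM} 32, 1985.

\bibitem{Kelsen} P.~Kelsen. On the parallel complexity of computing a
maximal independent set in a hypergraph. In {\em Proc.\ STOC}, 1992.

\bibitem{KPS} S.~Khanna, A.~Putterman, and J.~Song. On the parallel
complexity of finding a matroid basis. In {\em Proc.\ FOCS}, 2025.

\bibitem{Luby} M.~Luby. A simple parallel algorithm for the maximal
independent set problem. {\em SIAM J.~Comput.} 15, 1986.

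\bibitem{PP} J.~Park and H.~T. Pham. A proof of the Kahn--Kalai conjecture.
{\em J.~Amer.\ Math.\ Soc.} 37, 2024.

\bibitem{Razborov} A.~A. Razborov. Bounded arithmetic and lower bounds in
Boolean complexity. In {\em Feasible Mathematics II}, 1995.

\bibitem{YYI} Y.~Yoshida, M.~Yamamoto, and H.~Ito. An improved
constant-time approximation algorithm for maximum matchings. In
{\em Proc.\ STOC}, 2009.

\end{thebibliography}
\end{document}
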